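\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{CorB}{Corollary B}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Foliations invariant by primitive rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension and codimension, that a dominant rational map preserving a non-trivial holomorphic foliation has an iterate which either preserves a fibration or is a finite quotient of an affine map on an algebraic torus or an abelian variety.
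\end{abstract}
\maketitle

\section{Introduction}

Let $f:X\dto X$ be a dominant rational self-map of a complex projective variety of dimension $n$. We ask when $f$ can preserve a singular holomorphic foliation $\cF$ that is \emph{non-trivial}, meaning that its leaves have dimension strictly between $0$ and $n$. On surfaces the answer is due to Cantat and Favre~\cite{CF} for birational maps (see also~\cite{PS}), and to Favre and Pereira~\cite{FP} for non-invertible maps. In higher dimension, the most general results we know are those of Lo Bianco, Pereira, Rousseau and Touzet~\cite{LPRT}. They treat transversely projective foliations of codimension one, and endomorphisms of manifolds with Picard group $\mathbb Z$.

There are two evident sources of examples: invariant fibrations, and linear foliations on commutative groups. Call $f$ \emph{primitive} if no iterate of $f$ is semi-conjugate, by a dominant rational map, to a self-map of a variety of dimension strictly between $0$ and $n$. We show that a map preserving a foliation always belongs to one of the two sources.

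\begin{ThmA}
Let $f:X\dto X$ be a primitive dominant rational map preserving a non-trivial foliation $\cF$. Then there exist an algebraic torus or abelian variety $A$ and a generically finite dominant rational map $\pi:A\dto X$ such that:
\begin{itemize}
\item an iterate of $f$ lifts to an affine map of $A$;
\item $\pi^*\cF$ is linear, that is, invariant under all translations.
\end{itemize}
\end{ThmA}

In the spirit of~\cite{FP}, we call a map with the first property \emph{Latt\`es-like}. Nothing is assumed about the rank, the singularities or the transverse structure of $\cF$, nor about the topological or dynamical degrees of $f$. Primitivity cannot be dropped, since a product $\mathrm{id}\times g$ preserves every foliation pulled back from the first factor. We do not classify the foliations preserved by fibred maps.

Guedj asked whether a birational map which is not cohomologically hyperbolic must preserve a foliation. Bedford, Cantat and Kim~\cite{BCK} gave counterexamples by analysing explicit maps. By Theorem~A, every primitive map of this kind is a counterexample unless it is Latt\`es-like.

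The proof also applies to webs, which were studied on surfaces in~\cite{FP2}. One more case appears, modelled on symmetric products.

\begin{CorB}
Let $f$ be a primitive dominant rational map preserving a web with leaves of dimension strictly between $0$ and $n$. If $f$ is not Latt\`es-like, there are generically finite dominant maps $X'\dto X$ and $X'\dto Y^k$, with $k\ge2$, which semi-conjugate a self-map of $X'$ to an iterate of $f$ and to a product $g\times\dots\times g$. The leaves of the web then come from fibres of coordinate projections of $Y^k$.
\end{CorB}

The classification on surfaces rests on reduction of singularities and foliated Mori theory. We use neither. Instead we build polarizations $L_q$, distorted by $f$ by a bounded factor, compared with which the cotangent sheaves of $X$ and $\cF$ become negligible as $q\to\infty$. In the absence of invariant fibrations, their Seshadri constants are as large as their volumes allow. A Wronskian on $X\times X$ then shows that a vector field rescaled by $f$ comes from an algebraic group. The same Wronskian, used on a frame bundle, produces such a vector field from $\cF$.

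The idea of making a jet determinant vanish too much along the diagonal comes from the proof of canonical non-vanishing in~\cite{OA}. Versions with ordinary jets are in~\cite{J1,J2}, and~\cite{J1} uses exterior products in a way related to our Lemma~\ref{L:count}. Here the diagonal is replaced by the graph of a transcendental flow. We also borrow differentiation in the parameter~\cite{EKL}, the link between Seshadri constants and fibrations~\cite{HK,AI}, the scheme of zero estimates~\cite{Ph,Na}, and a jet argument from difference algebra~\cite{PZ,CH}. We prove all the forms we need.

Section~\ref{S:mobile} collects facts on divisors and invariant fibrations. Section~\ref{S:wr} constructs the polarizations and proves the main estimate, Proposition~\ref{P:key}. Section~\ref{S:simple} treats maps that have no invariant fibration even on a finite cover. Theorem~A and Corollary~B are deduced in Section~\ref{S:clas}.

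\section{Mobile divisors and rational maps}\label{S:mobile}

Varieties are irreducible and considered up to birational equivalence. A \emph{model} is smooth and projective. \emph{Very general} means generic over a countable algebraically closed field $\Bbbk$ over which the data are defined.

We use two classical results. A group of birational maps of bounded degree lies in an algebraic group acting regularly on some birationally equivalent variety (Weil's theorem,~\cite{We,HZ}). A very general leaf of a foliation without non-constant rational first integral is Zariski dense~\cite{Bo}.

\subsection{Mobile divisors}
Let $\dim Y=d$ and let $H$ be very ample on a fixed model. A \emph{mobile divisor} is a semiample $\mathbb Q$-divisor on some model, identified with its pull-backs to higher models. These divisors pull back functorially under dominant rational maps. Write $M\le L$ if $L-M$ is $\mathbb Q$-linearly equivalent to an effective divisor, and put $|L|=(L^d)^{1/d}$. For $L,M$ mobile and $L$ big, Siu's inequality~\cite[2.2.15]{La} reads
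\begin{equation}\label{E:siu}
M\le tL\quad\text{for rational }t>d\,(M\cdot L^{d-1})/L^d .
\end{equation}
A set of mobile divisors is \emph{bounded} if the degrees $M\cdot H^{d-1}$ are bounded, or equivalently if $M\le cH$ for a fixed $c$. This is unaffected by dominant pull-back.

A \emph{curve} $C$ is a non-constant map from a smooth projective curve, and $\mult_yC$ is the length of its fibre over $y$. For $y$ very general, the Seshadri constant and the width of $L$ are
\[
\eps(L)=\inf_{C\ni y}\frac{L\cdot C}{\mult_yC},\qquad
w(L)=\sup_{N,\ 0\ne s\in H^0(NL)}\frac{\mult_ys}{N}.
\]
They are monotone in $L$, and $\eps(L)\le|L|\le w(L)$. If $V\ni y$ is a subvariety of dimension $m$, then~\cite[5.1.9]{La}
\begin{equation}\label{E:sesh}
L^m\cdot V\ge\eps(L)^m\mult_yV .
\end{equation}

We often \emph{differentiate in the parameter}. Give positive weights to local coordinates, and let $s_x(y)=\sum a_\alpha(x)(y-x)^\alpha$ be a holomorphic family of global sections. Applying $\partial/\partial x_i$ lowers the generic weighted order at $x$ by at most the weight of $x_i$. If $p$ is the initial form of $s_x$ and $\partial_ip\neq0$, the new initial form is $-\partial_ip$. So at a very general point the initial forms of a linear system are closed under partial derivatives. The same holds for initial monomials.

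\begin{lemma}\label{L:chain}
Consider finitely many irreducible families of marked curves $(C,y)$, the marked points of each being dense in $Y$. Assume that only constant rational functions are constant on the general members of all the families. If $L\cdot C\le\delta\mult_yC$ for these members, then $w(L)\le d\delta$. Consequently, a sequence of mobile divisors with bounded degrees on the very general members is bounded.
\end{lemma}
\begin{proof}
Let $F^t(y)\subset H^0(NL)$ consist of the sections of multiplicity at least $t$ at $y$. Let $s_u\in F^t(y_u)$ depend holomorphically on a general member $(C_u,y_u)$. Its $u$-derivatives of order $<t-\delta N$ have multiplicity $>\delta N$ at $y_u$, so they vanish on $C_u$. The $u$-directions span the normal space to the total space of the family at a general point. Hence $F^t(y_u)\subset F^{t-\delta N}(y')$ for $y'\in C_u$.

Form chains $y_0,y_1,\dots$, where $y_0$ is very general and $y_{i+1}$ is a generic point of a generic member marked at $y_i$, all choices being independent. The loci $V_i$ of $y_i$ over $\overline{\Bbbk(y_0)}$ increase. Continue as long as some family raises the dimension, and stop at $V=V_j$, with $j\le d$. Every chain starting at a generic point $y$ of $V$ stays in $V$. As $y$ is conjugate to $y_0$ over $\Bbbk$, some such chain sweeps out a variety of dimension $\dim V$. This variety and all its conjugates over $\Bbbk(y)$ must equal $V$.

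Thus the Chow point of $V$ is $\psi(y)$ for a rational map $\psi$ defined over $\Bbbk$. This map is constant on $V$, hence on the general members of the families, hence everywhere. So $V$ is defined over $\Bbbk$ and $V=Y$. It follows that $F^t(y_0)=0$ for $t>d\delta N$. For the last claim use $M\cdot H^{d-1}\le w(M+H)^d$.
\end{proof}

\subsection{Rational maps}
A \emph{system} $(Y,g)$ is a variety with a dominant rational self-map. Its \emph{factors} correspond to the subfields $T\subset\C(Y)$ containing $\C$ that are \emph{stable}: $g^*T\subset T$. A \emph{cover} is a system mapping equivariantly, dominantly and generically finitely to some iterate $(Y,g^m)$. Covers of a factor pull back to covers of $Y$: take a periodic dominant component of the fibre product. An \emph{eigenfield} is a non-zero rational vector field $v$ with $v\circ g^*=\lambda\,g^*\circ v$ for some $\lambda\in\C^*$.

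A curve $C$ through a very general point $y$ spreads out over $\Bbbk$ into a family. Let $T(C)$ be the field of functions that are constant on $g^i(C')$ for all $i\ge0$ and very general members $C'$.

\begin{lemma}\label{L:gap}
The field $T(C)$ is stable, has transcendence degree $<d$, and is already defined by the conditions with $i<d$. If $T(C)=\C$ and $g^*L\le\kappa L$ with $\kappa\ge1$, then $w(L)\le d\kappa^d\,(L\cdot C)/\mult_yC$.
\end{lemma}
\begin{proof}
The fields $T_j$ defined by the conditions $i\le j$ decrease, are algebraically closed in $\C(Y)$, and have transcendence degree $<d$. So $T_j=T_{j+1}$ for some $j<d$. Since $g^*T_{j+1}\subset T_j$, this field is stable and equals $T(C)$. Now apply Lemma~\ref{L:chain} to the curves $g^i(C)$, $i<d$.
\end{proof}

The system is \emph{bounded} if the sequence $g^{j*}H$ is. This property passes to factors and covers. The functions $h:Y\dto\PP^1$ for which $g^{j*}h^*\cO(1)$ is bounded form, with the constants, a stable field $\cB(Y)$. It defines a bounded factor. For a product of systems,
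\begin{equation}\label{E:prod}
h\in\cB(Y\times Y')\ \Longrightarrow\ h(\cdot,y')\in\cB(Y)\ \text{ for very general }y'.
\end{equation}
Indeed $h(g^j\,\cdot,y')$ has the same degree as $h(g^j\,\cdot,g'^jy')$, both $y'$ and $g'^jy'$ being very general.

\subsection{Simple systems}
A system $(X,f)$ of dimension $n$ is \emph{simple} if it is unbounded and none of its covers has a factor of dimension strictly between $0$ and $n$. Its covers are then simple, and $\cB(X)=\C$.

\begin{lemma}\label{L:mod}
Let $X$ and $T$ be factors of a system $(Y,g)$, with $X$ simple. The components of the general fibres of $Y\dto T$ either map to points of $X$ or dominate $X$.
\end{lemma}
\begin{proof}
Replace $Y$ by its image in $X\times T$ and take Stein factorizations. The general fibres $V_\tau\subset X$ and $T_x\subset T$ are now irreducible. Suppose $0<\dim V_\tau<n$. Then $T_x\ne T$, so $x\mapsto T_x$ defines a factor of $X$ of positive dimension. By simplicity this map is generically finite.

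Hence, for large $m$, sending $(x,\tau)\in Y$ to the $m$-jet of $T_x$ at $\tau$ is a generically finite map onto a subvariety of a Grassmann bundle over $T$. Trivialize this bundle generically. Let $M$ be the big mobile divisor on $Y$ obtained from the Pl\"ucker class plus an ample class of $T$.

The iterates of $g$ act on jets at a very general $\tau$ by linear isomorphisms. So $M\cdot g^j(C)=M\cdot C$ for very general complete intersection curves $C\subset V_\tau$. Therefore $f^{j*}H\cdot C$ is bounded. The functions on $X$ constant on these curves form a stable field of transcendence degree $<n$, which must be $\C$. By Lemma~\ref{L:chain}, $f$ is bounded, a contradiction.
\end{proof}

\begin{lemma}\label{L:web}
Let $X$ be simple. Suppose that $X\times X$ has a factor of positive dimension such that the components of its general fibres are contracted by neither projection. Then $X$ has an eigenfield.
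\end{lemma}
\begin{proof}
By Lemma~\ref{L:mod}, these components dominate both copies of $X$. By the same lemma, applied to the factor generated by the given one and the second copy, they meet $X\times\{a\}$ in finite sets for general $a$. Their tangent spaces are thus graphs of isomorphisms $\varphi_a(x):T_xX\to T_aX$, rational in $(x,a)$.

View $\varphi_a$ as a rational coframe on $X$. By invariance, $f^{j*}\varphi_{f^j(a)}$ and $\varphi_a$ differ by a constant matrix. Arguing as for~\eqref{E:prod}, the entries of $\varphi_a\varphi_b^{-1}$ lie in $\cB(X)=\C$ for very general $(a,b)$. So the $\C$-span of the coframe $\varphi_a$ is independent of $a$, and is $f^*$-invariant. The span of the dual frame contains an eigenfield.
\end{proof}

\section{Wronskians along a vector field}\label{S:wr}

From now on $\lesssim$ denotes inequality up to a constant independent of the parameters $q,\rho,N$. The integer $N$ is always taken large and divisible once $q$ and $\rho$ are fixed.

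\subsection{Adapted polarizations}
A \emph{b-sheaf} on $Y$ is a finite-dimensional $\C(Y)$-vector space $E$ with an $\cO_\nu$-lattice $E_\nu$ for each divisorial valuation $\nu$. We require that on each model a given basis spans $E_\nu$ for all but finitely many prime divisors. For a Cartier divisor $D$ on a model, $H^0(E(D))$ is the set of elements lying in $E_\nu(D)$ for \emph{all} $\nu$. For a subspace $W$ of it, $\rk W$ is the dimension of its $\C(Y)$-span. If $\rk W=1$, the ratios of elements of $W$ define a map to projective space, and $M_W$ denotes the pull-back of a hyperplane.

We call $E$ \emph{$g$-stable} if it has a semilinear map $g^*$ sending bases to bases, with $g^*E_{g(\nu)}\subset E_\nu$ for all $\nu$. The basic example is $\Om_Y$, with the lattices of regular $1$-forms. Invariant subspaces and quotients inherit stable structures, and so do pull-backs under dominant equivariant maps.

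\begin{prop}\label{P:pol}
Let $(Y,g)$ be unbounded and $E$ a $g$-stable b-sheaf. There are big mobile divisors $L_q$, for rational $q\ge1$, such that:
\begin{enumerate}
\item $H\lesssim L_q\lesssim L_{2q}$, and $H^0(E^{\otimes j}(NH-NL_q))\ne0$ for some $j\le qN$;
\item $g^*L_q\lesssim L_q$, and the same holds uniformly for any set of dominant maps of bounded degree under which $E$ is stable;
\item if $D\le NL_q$, $j\le qN$, and $W\subset H^0(E^{\otimes j}(D))$ has rank one, then $M_W\lesssim NL_q$;
\item $|L_q|=o(q)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cS_q$ be the set of mobile $M$ such that $H^0(E^{\otimes j}(NH-NM))\ne0$ for some $N$ and some $j\le qN$. It is convex, contains $H$, and increases with $q$. On the fixed model, $E$ embeds in a sum of copies of $\cO(aH)$ for some $a>0$. Hence $M\cdot H^{d-1}\le(1+aq)H^d$ and $M\lesssim qH$ on $\cS_q$.

Choose $L_q\in\cS_q$ whose volume is at least half the supremum. For $M\in\cS_q$ we have $d\,M\cdot L_q^{d-1}\le(M+L_q)^d\le2^{d+1}L_q^d$, so $M\lesssim L_q$ by~\eqref{E:siu}. This gives (1). If $g^*H\le bH$ with $b\ge1$, pulling back the section in (1) shows that $g^*L_q/b\in\cS_q$. This gives (2). Multiplying by the section in (1) shows that $M_W/2N\in\cS_q$, whence (3).

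Suppose $|L_q|\gtrsim q$ along a sequence tending to infinity. Since $L_q\lesssim qH$, \eqref{E:siu} gives $qH\le cL_q$ for a fixed $c$. Pulling back the section in (1) by $g^i$ yields
\[
q\,g^{i*}H\cdot H^{d-1}\le c\,g^{i*}L_q\cdot H^{d-1}\le c\,(g^{i*}H+aqH)\cdot H^{d-1}.
\]
Divide by $q$ and let $q\to\infty$. Then $g$ is bounded, a contradiction.
\end{proof}

We say that $L_q$ is \emph{round} along a sequence $q\to\infty$ if $w(L_q)\lesssim\eps(L_q)$. Then $\eps(L_q)$, $|L_q|$ and $w(L_q)$ are comparable. By Lemma~\ref{L:gap} and (2), this always holds for a simple system.

\begin{lemma}\label{L:count}
If $L=L_q$ is round and $j\le qN$, every subspace $W\subset H^0(E^{\otimes j}(NL))$ satisfies $\dim W\lesssim(N|L|)^d\rk W$.
\end{lemma}
\begin{proof}
We may assume that $W$ maximizes $\dim W/\rk W$. Put $r=\rk W$, and write the elements of $W$ in a basis $s_1,\dots,s_r\in W$ of its span. Let $m$ be the largest integer with $2rm^d\le\dim W$. The elements whose coordinates have multiplicity at least $m$ at a very general point form a subspace $W'$ with $\dim W'\ge\frac12\dim W$. By maximality, $\rk W'\ge r/2$.

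Let $U$ be the rank one space spanned by $r$-fold exterior products of elements of $W$. It contains a non-zero element whose ratio to $s_1\wedge\dots\wedge s_r$ has multiplicity at least $mr/2$. By (3), $mr/2\le w(M_U)\lesssim rN|L|$.
\end{proof}

\subsection{A zero estimate}
Let $v\neq0$ be a rational vector field and $\rho\ge1$ an integer. Near a very general point choose coordinates $(u,z)$ with $v=\partial_u$. Give $u$ the weight $1/\rho$ and each $z_i$ the weight $1$. The resulting order $\ord_\rho$ does not depend on the coordinates. Define $w_\rho(L)$ like $w(L)$, with $\ord_\rho$ in place of the multiplicity.

\begin{lemma}\label{L:zero}
Let $L$ be big and mobile. Through a very general point $x$ passes a subvariety $V$ of some dimension $m<d$ such that, for a constant $c_d$, either
\begin{enumerate}
\item[(a)] $L^m\cdot V\le c_d\,L^d\,w_\rho(L)^{m-d}/\rho$; or
\item[(b)] $L^m\cdot V\le c_d\,L^d\,w_\rho(L)^{m-d}$, and $V$ contains the trajectory of $v$ through $x$.
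\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=Nw_\rho(L)/(2d+2)$. For $1\le l\le d+1$, let $F_l(x)\ne0$ be the space of sections of $NL$ with $\ord_\rho\ge lt$ at $x$. Their base loci increase and contain $x$. So for some $l$, those of $F_l(x)$ and $F_{l+1}(x)$ share a component $V_x\ni x$, of codimension $e=d-m\geq1$.

Let $x$ vary in a small ball over which the $V_x$ form a family $\mathcal V=\{(x,y):y\in V_x\}$. It contains the diagonal, so it is generically submersive over both factors. Near a general point it has equations $\zeta_i=x_i-\psi_i(x'',y)$, where $x_i$ runs over $e$ of the coordinates of $x$ and $x''$ denotes the others. We can take $u$ among the $x_i$ unless $\partial_u$ is tangent to $\mathcal V$. In that event $V_x$ is constant along the trajectory of $x$, and so contains it.

If $s_x\in F_{l+1}(x)$, its $x$-derivatives of weight at most $t$ lie in $F_l(x)$ and vanish on $V_x$. So $s_x$ lies in the ideal generated by the monomials in $\zeta$ of weight $>t$. This ideal has colength at least $t^e/e!$ along $V_x$, and at least $\rho t^e/e!$ if $u$ is among the $x_i$.

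Intersect $e$ general members of $F_{l+1}(x)$ successively, keeping only the components that contain $V_x$. As $L$ is nef, the colength times $(NL)^m\cdot V_x$ is at most $(NL)^d$.
\end{proof}

\subsection{The main estimate}
On $Y\times Y$, write $\tilde v=(v,v)$, and let $L\boxtimes L$ be the sum of the two pull-backs of $L$. Projecting curves shows that $\eps(L\boxtimes L)\ge\eps(L)$.

\begin{prop}\label{P:key}
Let $(Y,g)$ be unbounded and $v\ne0$ a rational vector field. Let $E$ be a stable b-sheaf having as direct summands $\Om_Y$ and a b-sheaf $\cA$ of functions with $\cA_\nu\supset\cO_\nu+i_v\Om_{Y,\nu}$ for all $\nu$. Suppose that $L=L_q$ is round along a sequence.

Then for every $\eta>0$ there is an integer $\rho$ with the following property. For large $q$ in the sequence, the trajectory of $\tilde v$ through a very general point lies in a subvariety $V\subsetneq Y\times Y$ such that
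\[
(L\boxtimes L)^m\cdot V\le\rho\,(\eta\tau)^m,\qquad\text{where } m=\dim V,\quad\tau=|L|\rho^{-1/2d}.
\]
\end{prop}
\begin{proof}
We claim that for any fixed $\Lambda\geq1$ we have $w_\rho(L\boxtimes L)>\Lambda\tau$, provided $\rho$ is large and then $q$ is large. This suffices. Indeed $(L\boxtimes L)^{2d}\lesssim\rho\tau^{2d}$, so Lemma~\ref{L:zero} gives $V$ of degree $\lesssim\tau^m/\Lambda$ in case (a) and $\lesssim\rho\tau^m/\Lambda$ in case (b), with constants independent of $\Lambda$. Since $\tau\lesssim\eps(L\boxtimes L)$, case (a) contradicts~\eqref{E:sesh} for large $\Lambda$.

Suppose then that $w_\rho(L\boxtimes L)\le\Lambda\tau$. Constants may now depend on $\Lambda$. Pulling back sections from the first factor gives
\begin{equation}\label{E:wL}
w_\rho(L)\le\Lambda\tau .
\end{equation}

\noindent{\bf 1. A non-zero Wronskian.} Take coordinates straightening $\tilde v$ at a very general point, the first one having weight $1/\rho$. Fix a monomial order refining the weights. Let $\Gamma_N\subset\mathbb N^{2d}$ be the set of initial exponents of sections of $N(L\boxtimes L)$, and let $a_i$ be its largest $i$-th coordinate. Then $a_1\le\Lambda\rho\tau N$ and $a_i\le\Lambda\tau N$ for $i>1$, while $\#\Gamma_N\gtrsim\rho(\tau N)^{2d}$. So each $a_i$ is comparable to its upper bound.

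The set $\Gamma_N$ is closed under lowering coordinates, so $\Gamma_{2dN}$ contains the integer points of $\prod[0,a_i]$. Hence, for a fixed $\delta>0$, the sections of $N(L\boxtimes L)$ generate all jets of weight $<\delta\tau N$. The number of these jets is $R\gtrsim\rho(\tau N)^{2d}=(N|L|)^{2d}$. Choose a space $W$ of $R$ sections mapping isomorphically onto them, with basis $(s_i)$, and put
\[
\mathcal W=\det\bigl(\partial^\beta\tilde v^as_i\bigr)\ne0,\qquad |\beta|+a/\rho<\delta\tau N .
\]
Here $\partial$ denotes $2d-1$ local vector fields completing $\tilde v$ to a frame.

A change of frame or of trivialization acts triangularly for the filtration by weights. So $\mathcal W$ is a rational section of $RN(L\boxtimes L)$ twisted by the $j$-th power of $\det(T_{Y\times Y}/\tilde v)^*$, with $j\le\delta\tau NR$. Contraction with $\tilde v$ identifies the latter line with the canonical bundle.

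Fix a very general $x$ and put $\sigma_x=\mathcal W(x,\cdot)$. Let $\nu$ be a divisor on a model of the second factor, along which $v$ has a pole of order $e\ge0$. Each derivative raises pole orders by at most $2e$; there are no poles if $e=0$. We may take for $\partial$ the fields $\partial_z$ at $x$ and the coordinate fields at a general point of $\nu$. Therefore
\[
0\neq\sigma_x\in U:=H^0\bigl((\det\Om_Y)^{\otimes j}\otimes\cA^{\otimes j'}(RNL)\bigr),\qquad j'=\lceil2\rho\delta\tau NR\rceil .
\]
The space $U$ has rank one and does not depend on $x$. Since $|L|=o(q)$, Proposition~\ref{P:pol}(3) applies for large $q$. With~\eqref{E:wL} it gives, at the point $x$,
\begin{equation}\label{E:up}
\ord_\rho\sigma_x\le w_\rho(M_U)\lesssim RN\tau .
\end{equation}

\noindent{\bf 2. Vanishing on the graph of the flow.} Put $\ell=2\lfloor\theta N|L|\rfloor$ and $k=\rho\ell$, where $\theta>0$ is a small constant. Let $\phi_t$ be the formal flow of $v$. In local coordinates put $\xi=y'-\phi_t(y)$, so that $I=(\xi)$ is the ideal of its graph. Let $B=\C[t]/(t^k)$. Let $Q\subset W\otimes B$ be the submodule of elements lying in $I^\ell+(t^k)$ at the generic point of the diagonal.

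Filter $(W\otimes B)/Q$ by the order $a<k$ in $t$, then by the order $i<\ell$ in $\xi$. The coefficient of $t^b$ in $\phi_t(y)$ has a pole of order at most $2be$ along $\nu$. So the piece of index $(a,i)$ embeds in $H^0(\Sym^i\Om_Y\otimes\cA^{\otimes2a}(2NL))$. For large $q$, Lemma~\ref{L:count} gives
\[
\dim (W\otimes B)/Q\lesssim k\,\ell^d(N|L|)^d\lesssim\theta^dkR .
\]
Fix $\theta$, independently of $\rho$, so that this dimension is at most $kR/4$.

By the theory of elementary divisors there is a $B$-basis $(e_i)$ of $W\otimes B$ with $Q=\bigoplus t^{b_i}Be_i$ and $\sum b_i\le kR/4$. At least half of the $b_i$ are at most $k/2$. Since $t$ and $\xi$ are independent coordinates, the corresponding $e_i$ lie in $I^\ell+(t^{k/2})$.

\smallskip
\noindent{\bf 3. Conclusion.} Lift the $e_i$ to $W[t]$. Their Wronskian is $\mathcal W$ times a unit of $\C[[t]]$. The field $\tilde v$ preserves $I$, and $\delta\tau N\le\ell/2$ if $\rho$ is large. So at least $R/2$ columns have all their entries in $I^{\ell/2}+(t^{k/2})$, and
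\[
\mathcal W\in\bigl(I^{\ell/2}+(t^{k/2})\bigr)^{\lceil R/2\rceil}.
\]
In straightening coordinates centred at $x$ we have $I=(u'-u-t,\,z'-z)$. As $\mathcal W$ does not involve $t$, we may put $u=z=0$ and $t=u'$. We obtain $\ord_\rho\sigma_x\ge\ell R/4\gtrsim RN|L|$. With~\eqref{E:up} this gives $\rho^{1/2d}\lesssim1$, which is false for large $\rho$.
\end{proof}

\section{Foliations on simple systems}\label{S:simple}

In this section $(X,f)$ is simple of dimension $n$, and $K=\C(X)$.

\subsection{Eigenfields}

\begin{prop}\label{P:group}
If $X$ has an eigenfield $v$, then $X$ is a cover of an affine map on an algebraic torus or an abelian variety.
\end{prop}
\begin{proof}
The lattices $\cA_\nu=\cO_\nu+i_v\Om_{X,\nu}$ form a stable b-sheaf. By Proposition~\ref{P:key} for $\Om_X\oplus\cA$, very general trajectories of $\tilde v$ are not Zariski dense. So the stable field $J$ of its rational first integrals is not $\C$. On the other hand, $v$ has only constant first integrals, by simplicity.

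Let $K_0\subset K$ be the smallest subfield with $J\subset\mathrm{Frac}(K_0\otimes K)$. It is generated by the functions $h(\cdot,a)$, for $h\in J$ and $a$ general. So it is stable and different from $\C$, and $X$ is a cover of the corresponding factor $(X_0,f_0)$.

Choose finitely many generators $h_i(\cdot,a_i)$. For small $t$,
\[
h_i(\phi_t(x),a_i)=h_i(x,\phi_{-t}(a_i)).
\]
Thus the local flow descends to birational maps of $X_0$ of bounded degree. Their Zariski closure is stable under composition and inversion. By Weil's theorem it is a connected commutative algebraic group $A$. It has a dense orbit because $v$ has no first integral, so we may take $X_0=A$. As $f_0\circ\phi_t=\phi_{\lambda t}\circ f_0$, the difference $f_0(x+a)-f_0(x)$ is independent of $x$ for a Zariski dense set of $a$. So $f_0$ is affine.

The maximal connected affine subgroup of $A$, and its toric and unipotent parts, are preserved by all endomorphisms. By simplicity, $A$ is an abelian variety, a torus or a vector group. In the last case $f_0$ would be bounded.
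\end{proof}

The rest of the section proves the following.

\begin{prop}\label{P:field}
If $f$ preserves a non-trivial foliation, then some cover of $X$ has an eigenfield.
\end{prop}

Passing to a cover, assume that $\cF$ has minimal rank among the non-trivial invariant foliations on all covers. It has no non-constant first integral, so its very general leaf is Zariski dense. Let $\mathcal N^*\subset\Om_X$ be its conormal space and $\Om_\cF=\Om_X/\mathcal N^*$.

A \emph{submodule} is an $f^*$-invariant $K$-subspace. Choose a composition series of $\Om_X$ passing through $\mathcal N^*$, with quotients $E_b$. Passing to a cover on which its length is maximal, we may assume that the $E_b$ remain irreducible on all covers. Let $E=\bigoplus E_b$, with its induced b-sheaf structure.

\subsection{Jets along the leaves}
The transcendence of the leaves produces many symmetric tensors of high degree with few poles.

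\begin{lemma}\label{L:pos}
There are a sum $E_+$ of some of the $E_b$, one of which is isomorphic to a submodule of $\Om_\cF$, a sequence $q\to\infty$, and integers $1\le\mu=o(q)$ with the following property. Let $m=\dim_KE_+$. For large divisible $N$ there is a $\C$-subspace $\Pi\subset\Sym^{\le2qN}E_+$ with $\rk\Pi\gtrsim(qN)^m$ and
\[
\Pi\otimes\beta\subset H^0\bigl(\Sym^{\le2qN}E_+\otimes\Om_X^{\otimes i}\otimes E^{\otimes j}(D)\bigr)
\]
for some non-zero tensor $\beta$, where $i+j\lesssim qN$ and $D\lesssim\mu NH$.
\end{lemma}
\begin{proof}
Let $L=L_q$ be attached to $E$. It is round.

\smallskip
\noindent{\bf 1. Initial forms.} Take local coordinates $(u,z)$ in which the leaves are $\{z=\mathrm{cst}\}$. Give the $u_i$ weight $1/\rho$ and the $z_i$ weight $1$, where now $\rho>1$ is irrational. Initial forms are then well-defined bihomogeneous elements of $\Sym(\Om_\cF\oplus\mathcal N^*)$.

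Let $R_N$ be the $K$-space of initial forms of $H^0(NL)$ at the generic point. Taking further initial terms along the composition series, with multidegrees ordered lexicographically, gives a multigraded space $R'_N\subset\Sym E$. Both spaces have dimension $h^0(NL)$ and are closed under partial derivatives. Both are multiplicative in $N$. By Proposition~\ref{P:pol}(2), $f^*$ maps $R_N$ into $R_{cN}$ and $R'_N$ into $R'_{cN}$, for a fixed $c$. We claim, for another constant $c$:
\begin{itemize}
\item[($*$)] if $R_N\cap\Sym^j\Om_\cF\ne0$, then $\Sym^{\le j/n}E'\subset R_{cN}$ for some non-zero submodule $E'\subset\Om_\cF$. If $R'_N\cap\Sym^jE_b\ne0$, then $\Sym^{\le j/n}E_b\subset R'_{cN}$.
\end{itemize}
The annihilator of $R_N\cap\Sym\Om_\cF$ is a graded ideal. Put $e=\lceil j/n\rceil$. If its part of degree $e$ had no non-trivial zero, it would contain a maximal regular sequence. The ideal would then contain all forms of degree $>n(e-1)$, in particular all those of degree $j$. So, over $\overline K$, there are non-zero $\alpha\in\Om_\cF$ with $\alpha^e\in R_N$. Their span $E_0$ is defined over $K$, and $\Sym^{\le e}E_0\subset R_{nN}$. Take $E'=\sum_{i<n}Kf^{i*}E_0$. The proof for $E_b$ is the same.

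\smallskip
\noindent{\bf 2. Choice of $q$ and $\rho$.} Let $a(q,\rho)$ be the supremum of $j/N$ over the pairs with $R_N\cap\Sym^j\Om_\cF\ne0$. Then $a(q,\rho)\le\rho\,w(L_q)=o(q)$ for fixed $\rho$.

For fixed $q$, on the other hand, $a(q,\rho)\to\infty$ with $\rho$. Indeed the leaf is Zariski dense of dimension $<n$. So there are sections whose restriction to it has finite order $j$ with $j/N$ arbitrarily large. For $\rho>j$ their initial forms lie in $\Sym^j\Om_\cF$.

Given $q_0$, choose $\rho$ with $a(q_0,\rho)>q_0$. Let $q$ be the first of the numbers $2^iq_0$ with $a(q,\rho)\le q$. Since $L_{q/2}\lesssim L_q$, we get $q\lesssim a(q,\rho)\le q$. We use only such pairs, with $q_0\to\infty$. The degree in $\mathcal N^*$ of an initial form is at most $w(L)N$. So all elements of $R'_N$ have degree at most $2qN$.

Let $a_b$ be the supremum of $j/N$ over the pairs with $R'_N\cap\Sym^jE_b\ne0$. By differentiation, $a_bN$ bounds the degree in $E_b$ on all of $R'_N$. After extracting a subsequence, each $b$ is either \emph{long}, with $a_b\gtrsim q$, or \emph{short}, with $a_b=o(q)$. Let $E_+$ be the sum of the long factors, and let $\mu=o(q)$ be a positive integer bounding the sum of the short $a_b$.

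An irreducible submodule of the $E'$ given by ($*$), with $j\gtrsim qN$, maps isomorphically onto some $E_b$. For large $q$ this factor is long. By ($*$) and multiplicativity there is a fixed $\delta>0$ with
\begin{equation}\label{E:long}
\Sym^{\le\delta qN}E_+\subset R'_N .
\end{equation}

\noindent{\bf 3. Global tensors.} Put $h=h^0(NL)$. Filter $H^0(NL)\otimes H^0(NL)$ by weighted order along the diagonal, then by multidegree. The graded pieces embed in the spaces $H^0(\bigotimes_b\Sym^{j_b}E_b(2NL))$. To check regularity at $\nu$, expand at a general point of $\nu$ on a model. There $\cF$ is regular and the composition series consists of subbundles.

The sum $S$ of these pieces lies in $R'_N$ and has dimension $h^2$ over $\C$. Since $h\gtrsim(N|L|)^n$, Lemma~\ref{L:count} applied to each piece gives $\rk S\gtrsim h$.

\smallskip
\noindent{\bf 4. Removing the short factors.} Fix a basis $\omega_1,\dots,\omega_n$ of $\Om_X$ adapted to the composition series. View elements of $\Sym E$ as polynomials in the short basis vectors, with coefficients in $\Sym E_+$. Let $\Pi$ be the $\C$-span of the coefficients of elements of $S$.

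Fix a monomial order on the short variables, and let $\Gamma$ be the set of leading monomials of $R'_N$. Then $\rk S\le\#\Gamma\cdot\rk\Pi$. Multiplying~\eqref{E:long} by one element for each monomial of $\Gamma$ gives
\[
\#\Gamma\cdot(qN)^m\lesssim\dim_KR'_{2N}\lesssim h .
\]
Hence $\rk\Pi\gtrsim(qN)^m$.

Let $D_0\geq0$ bound the poles of the $\omega_i$ on the fixed model, and put $\omega=\omega_1\wedge\dots\wedge\omega_n$. By Cramer's rule, any coordinate of an element of $\Om_{X,\nu}$, multiplied by $\omega$, lies in $\Om_{X,\nu}^{\otimes n}(nD_0)$. We may therefore take for $\beta$ the product of $\omega^{\otimes\mu N}$ and a non-zero section of $E^{\otimes j}(2NH-2NL)$, with $D=2NH+n\mu ND_0$.
\end{proof}

\subsection{Frames}
Consider the bundle of frames $p:\C^m\to E^*_{+,x}$ that respect the decomposition into long factors. The map $f$ lifts to it. We allow the lift to be multiplied by a non-zero constant on each factor, and we allow $X$ to be replaced by a cover. Among all these choices, take an invariant principal subbundle $\pi:P\to X$, over a Zariski open set, whose algebraic group $G$ has minimal dimension.

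Passing to a periodic component of $P/G^0$, we may assume that $G$ is connected. It acts irreducibly on each factor. So it is reductive, and its centre acts by scalars on each factor. Write $g$ for the lifted map on $P$.

\begin{lemma}\label{L:frames}
We have $\cB(P)=\C$. Moreover, let $l\in\{1,2\}$ and let $C$ be a curve through a very general point of $P^l$. If $T(C)\cap\C(X^l)=\C$, then $T(C)=\C$.
\end{lemma}
\begin{proof}
The group $G$ commutes with $g$, so it acts on $\cB(P)$, with field of invariants $\cB(X)=\C$. By Rosenlicht's theorem, the factor defined by $\cB(P)$ is a homogeneous space $G_1\backslash G$. The map $g$ acts on it through an element $\gamma$ normalizing $G_1$. The fibre $Q$ over the origin is a principal $G_1$-bundle, and $g(Q)\subset Q\gamma$.

By minimality, $G_1$ and $\gamma$ generate a Zariski dense subgroup of $G$. So $G_1$ is normal with commutative quotient, and we may choose $\gamma$ central. After rescaling the lift by $\gamma^{-1}$, the bundle $Q$ is invariant. Thus $G_1=G$ and $\cB(P)=\C$. By~\eqref{E:prod}, $\cB(P^2)=\C$ as well.

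Let $h\in T(C)$. The functions $h\circ g^j$ are constant on the curves $g^i(C)$. They have bounded degree on complete intersection curves in the fibres of $P^l\to X^l$, because $g^j$ is linear on frames. Only constants are constant on all these curves. Lemma~\ref{L:chain} gives $h\in\cB(P^l)=\C$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:field}}
\

\noindent{\bf 1. Suppose that $G$ is trivial.} By Lemma~\ref{L:pos} there is a non-zero leafwise form $\alpha\in\Om_\cF$ with $f^*\alpha=\lambda\alpha$, $\lambda\in\C^*$. The distribution $\ker\alpha\cap\ker d\alpha\subset T_\cF$ is integrable and invariant. It is zero by minimality of $\cF$. If $d\alpha$ is non-degenerate along the leaves, define $v\in T_\cF$ by $i_vd\alpha=\alpha$. Otherwise $\ker d\alpha$ is a line, and we take $v$ in it with $\alpha(v)=1$. In both cases $v$ is an eigenfield.

\smallskip
\noindent{\bf 2. Suppose that $G$ is not trivial.} Choose $\C^*\subset G$, and let $v$ be its generator on $P$. Let $\cA_\nu$ be generated by $1$, by $i_v\Om_{P,\nu}$, and by the coordinates of the elements of $(\pi^*E_+)_\nu$ in the tautological frame. The b-sheaf $\Om_P\oplus\cA\oplus\pi^*E$ is stable under $g$ and under $\C^*$. With $q,\mu$ as in Lemma~\ref{L:pos}, put $q'=q/\mu\to\infty$. From now on $L$ denotes the divisor $L_{q'}$ on $P$ attached to this b-sheaf, and $d=\dim P$.

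Call a curve \emph{vertical} if $\pi$ contracts it. We claim that vertical curves through a very general point $p$ satisfy
\begin{equation}\label{E:vert}
L\cdot C\gtrsim q'\mult_pC .
\end{equation}
At $x=\pi(p)$, the space $\Pi$ gives $r=\rk\Pi\gtrsim(qN)^m$ independent polynomials of degree at most $2qN$ on $E^*_{+,x}\subset\PP^m$. Their mobile divisor $M$ satisfies $M\le\cO(2qN)$. If the image of the map they define has dimension $m'$, its degree lies between $r-m'$ and $(2qN)^{m'}$. So $m'=m$ and $M^m\gtrsim(qN)^m$. By~\eqref{E:siu}, $\cO(qN)\lesssim M$.

Choose $e\in\C^m$ in a fixed basis so that $p\mapsto p(e)$ is not constant on $C$. We take this basis generic and then $p$ generic over it, so that $p(e)$ is very general in $E^*_{+,x}$. Let $U$ be the space of functions $p\mapsto s(p(e))$, for $s\in\Pi$. Then $M_U\cdot C\gtrsim qN\mult_pC$. On the other hand, $U\otimes\pi^*\beta$ consists of tensors of degree $\lesssim qN=q'\mu N$ with poles bounded by $\pi^*D\lesssim\mu NL$. So $M_U\lesssim\mu NL$ by Proposition~\ref{P:pol}(3). This proves~\eqref{E:vert}.

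Since $\eps(L)\le|L|=o(q')$, a curve $C$ with $L\cdot C\le2\eps(L)\mult_pC$ is not vertical. So $T(C)\cap\C(X)=\C$ by simplicity. By Lemmas~\ref{L:frames} and~\ref{L:gap}, $L$ is round.

\smallskip
\noindent{\bf 3. A fibration of $X\times X$.} We keep the assumption of Step~2. Apply Proposition~\ref{P:key} on $P$ with $\eta$ small, obtaining $\rho$, $\tau$ and $V$. The constants below do not depend on $\eta$. Let $\Sigma\subset\C^*$ be the group of $\rho$-th roots of unity. By Proposition~\ref{P:pol}(2), the average of the $\Sigma$-translates of $L$ is comparable to $L$, uniformly in $\rho$. Replace $L$ by this average.

Then $L\boxtimes L$ descends to a mobile divisor $\bar L$ on the quotient $Z$ of $P\times P$ by the diagonal action of $\Sigma$. It satisfies $g^*\bar L\lesssim\bar L$ and $|\bar L|\gtrsim\tau$. The variety $V$ contains the $\Sigma$-orbit of a very general point $z$. So its image cycle in $Z$ has multiplicity at least $\rho$ at the image $\bar z$. By~\eqref{E:sesh} there is a reduced irreducible curve $C\ni\bar z$ with
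\begin{equation}\label{E:short}
\bar L\cdot C\lesssim\eta\tau\mult_{\bar z}C .
\end{equation}
For small $\eta$, Lemma~\ref{L:gap} forces $T(C)\ne\C$.

Some component $\tilde C\ni z$ of the preimage of $C$ satisfies
\[
(L\boxtimes L)\cdot\tilde C/\mult_z\tilde C\lesssim\rho\eta\tau=o(q').
\]
Suppose that one of its two projections to $X$ is constant. By~\eqref{E:vert}, the corresponding projection to $P$ is constant too. The other $\Sigma$-translates of $\tilde C$ then miss $z$. So $\tilde C$ has the same degree and multiplicity as $C$, and~\eqref{E:short} gives $\eps(L)\lesssim\eta|L|$. For small $\eta$ this contradicts roundness.

Finally $T(\tilde C)\supset T(C)\ne\C$. By Lemma~\ref{L:frames}, the stable field $T(\tilde C)\cap\C(X\times X)$ is not $\C$. The general fibres of the factor it defines contain images of curves in the family of $\tilde C$. So neither projection contracts them, and Lemma~\ref{L:web} provides an eigenfield. \qed

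\section{The classification}\label{S:clas}

\subsection{Products}
A primitive map may become fibred on a cover. The next lemma deals with this possibility.

\begin{lemma}\label{L:split}
Let $(Y,g)$ be a simple system with no eigenfield on any cover. Let $\cF$ be an invariant foliation on a cover of a product of systems $Y\times Y'$. Then $T_\cF$ contains $T_Y$ or is contained in $T_{Y'}$.
\end{lemma}
\begin{proof}
Let $P,P'$ be the bundles of all tangent frames of $Y,Y'$, modelled on vector spaces $V,V'$. As in Lemma~\ref{L:frames}, $\cB(P)$ defines a homogeneous space of $\GL(V)$. A general fibre $Q$ over it is a principal bundle under a subgroup $G_1$, and $g(Q)\subset Q\gamma$ with $\gamma$ normalizing $G_1$. A periodic component $Y_1$ of $Q/G_1^0$ is a cover of $Y$.

Reading $T_\cF$ in frames gives a multivalued algebraic map $\Gamma$ from $P\times P'$ to a Grassmannian of $V\oplus V'$. Its coordinates are invariant under the dynamics, hence so are the coefficients of their minimal polynomials. By~\eqref{E:prod}, $\Gamma$ is locally constant on $Q\times\{p'\}$ for very general $p'$. So $\Gamma$ is a $G_1^0$-stable subspace, and $\Gamma\cap V$ defines a foliation on $Y_1$.

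The $G_1^0$-stable subspaces of $V$ of this dimension that define foliations form a projective algebraic set preserved by $\gamma$. By Borel's fixed point theorem, a power of $\gamma$ fixes one of them. Proposition~\ref{P:field} then shows that $\Gamma\cap V$ is $V$ or $0$.

In the second case $(h-1)\Gamma\subset\Gamma\cap V=0$ for all $h\in G_1^0$. So $G_1^0$ fixes the projection of $\Gamma$ to $V$ pointwise. If this projection were non-zero, an eigenvector of $\gamma$ in $V^{G_1^0}$ would give an eigenfield on $Y_1$.
\end{proof}

\begin{thm}\label{T:clas}
Let $(X,f)$ be primitive of dimension at least $2$. Every cover $X_1$ of $X$ has a cover $X'$ of one of the following types.
\begin{enumerate}
\item $X'$ is an algebraic torus or an abelian variety with an affine map, and all its invariant foliations are linear.
\item $X'$ is a cover of a power $(Y^k,g\times\dots\times g)$, and all its invariant foliations come from coordinate projections.
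\end{enumerate}
\end{thm}
\begin{proof}
Suppose first that $f$ is bounded. Its iterates have no non-constant invariant function on $X$, hence none on $X_1$, as minimal polynomials show. By Weil's theorem, an iterate acts on $X$ and on $X_1$ as a translation with dense orbits of a connected commutative group. The map $X_1\dto X$ is then an isogeny. By primitivity, $X$ has no proper connected subgroup of positive dimension, so it is an abelian variety. A foliation invariant under a translation with dense orbits is linear. We are in case (1).

Suppose now that $f$ is unbounded. We use the following remark twice. If $K'/K$ is a finite extension of stable fields, the fields $K\cdot f^{j*}K'$ decrease with $j$. Replacing $K'$ by one of them for large $j$, we get a cover that is isomorphic to its own pull-back by $f$. It still dominates the original cover, through $f^{j*}$.

\smallskip
\noindent{\bf 1.} Let $Y$ have minimal positive dimension among the factors of covers of $X$. By the remark, we may assume that it is a factor of a cover whose general fibres over $X$, of cardinality $e$, are mapped bijectively to one another. A periodic component of the variety of orderings of these fibres is a Galois cover $X'$ with $e$ equivariant maps to $Y$.

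The field generated by the $e$ copies of $\C(Y)$ is Galois-invariant, so it is algebraic over its intersection with $\C(X)$. By primitivity it has transcendence degree $\dim X$. In particular $Y$ is unbounded, hence simple. By Lemma~\ref{L:mod}, each copy of $\C(Y)$ is algebraic over the preceding ones or independent of them. So $X'$ is a cover of some $Y^k$. Enlarge it so that it also covers $X_1$. If no cover of $Y$ has an eigenfield, Lemma~\ref{L:split} applied to each factor gives case (2).

\smallskip
\noindent{\bf 2.} Otherwise, by Proposition~\ref{P:group}, we may assume that $X'$ covers an affine map $\varphi$ of a torus or abelian variety $A$. By~\eqref{E:prod}, $\cB(A)=\C$. Take for $X'$ the normalization of $A$ in $\C(X')$. By the remark, we may assume that it is its own pull-back by the \'etale map $\varphi$. Its branch divisor $D$ then satisfies $\varphi^*D=D$.

Suppose $D\ne0$. If $A$ is abelian, the ratios of sections of $2D$ lie in $\cB(A)$. If $A$ is a torus, $\varphi$ preserves the Newton polytope of $D$ up to translation, and the differences of its vertices are characters in $\cB(A)$. Both are impossible. So $X'\to A$ is \'etale by purity of the branch locus, and $X'$ is a group of the same kind with an affine map.

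The field $\cB(X')$ is invariant under translations, in particular under deck transformations. So it is algebraic over $\cB(A)=\C$. The dynamics transforms the Gauss map of an invariant foliation by a constant linear map. Its coordinates therefore lie in $\cB(X')=\C$, and the foliation is linear.
\end{proof}

\subsection{Proof of Theorem A and Corollary B}
For Theorem~A, apply Theorem~\ref{T:clas} with $X_1=X$. In case (2) the leaves of $\cF$ would be algebraic. They would form an invariant fibration, against primitivity. So case (1) holds.

For Corollary~B, consider the variety of orderings of the local foliations that make up the web at a general point. The map $f$ lifts to it. A periodic component is a cover $X_1$ on which the web splits into invariant foliations. The two cases of Theorem~\ref{T:clas} are the two cases of the corollary. \qed

\end{document}
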